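\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{example}[proposition]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\BX}{\mathbb X}
\newcommand{\BM}{\mathbb M}
\newcommand{\BP}{\mathbb P}
\newcommand{\BE}{\mathbb E}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\I}{\mathbf 1}
\numberwithin{equation}{section}

\begin{document}
\title{Amenability and the uniqueness of the infinite cluster\\ in the random connection model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We study the number of infinite clusters in a Poisson driven random connection model (RCM). In an arbitrary RCM, a point inserted at random into a set of finite measure joins two clusters having at least $n$ points in this set with probability at most $2/\sqrt n$. It follows that an irreducible stationary marked RCM on an amenable unimodular group has at most one infinite cluster, whatever its connection function. Chebunin and Last proved this for $\R^d$ and finite mean degree. We then prove the converse. On every other locally compact second countable group, every irreducible invariant (unmarked) RCM with finite mean degree has infinitely many infinite clusters for an interval of intensities. This establishes the Benjamini--Schramm dichotomy for the RCM on homogeneous spaces.
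\end{abstract}

\section{Introduction}

Let $\eta$ be a Poisson process with intensity measure $t\lambda$ on a Polish space $\BX$, where $t>0$ and $\lambda$ is $\sigma$-finite and diffuse. Given a symmetric measurable function $\varphi\colon\BX^2\to[0,1]$, join any two points $x,y\in\eta$ with probability $\varphi(x,y)$, making all decisions independently. The resulting graph $\xi$ is the {\em random connection model} (RCM) \cite{Pen,MR}, and its components are called {\em clusters}. The model is {\em irreducible} if almost every pair of added points is connected with positive probability. Its infinite clusters are {\em deletion stable} if, for almost every $x$, a point added at $x$ is almost surely adjacent to at most one of them.

Chebunin and Last \cite{CL} proved that an irreducible stationary marked RCM on $\R^d$ has at most one infinite cluster, provided that the typical vertex has finite expected degree. They obtain deletion stability from differentiability and convexity properties of the cluster density. In Remarks 6.8 and 11.9 of \cite{CL} they suggest an extension to amenable homogeneous spaces, and they leave open how deletion stability can be proved or disproved on non-amenable spaces.

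In this paper we remove the moment assumption and determine on which homogeneous spaces the uniqueness theorem holds. Theorem \ref{t:general} is a quantitative form of deletion stability, valid for every RCM. It yields uniqueness on all amenable unimodular groups (Theorem \ref{t:unique}), even if the degrees are infinite. On all other groups we show that uniqueness fails just above the critical intensity, for {\em every} integrable, invariant and irreducible connection function (Theorem \ref{t:nonunique}). This converse is proved for models without marks.

For lattice percolation, uniqueness goes back to \cite{AKN,BK}, and non-summable edge probabilities are covered by \cite{GKN}. Our Theorem \ref{t:general} rests on the fluctuation idea of Aizenman, Kesten and Newman \cite{AKN}. It is a Poisson counterpart of Hutchcroft's two-ghost inequality \cite{HutLoc}, with a constant that does not depend on the degrees.

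Benjamini and Schramm \cite{BS} conjectured that percolation on a non-amenable quasi-transitive graph has a non-uniqueness phase. For bond percolation, Hutchcroft proved this in the non-unimodular and the hyperbolic case \cite{HutNon,HutHyp}, and he introduced the approach via the $L^2$-norm of the two-point function which we follow. The remaining case was settled in a recent preprint of OpenAI \cite{OAI}. These results concern a fixed graph of bounded degree and do not apply to the RCM. In hyperbolic space, Tykesson \cite{Tyk} found a non-uniqueness phase for the Boolean model in the plane, and for large radii in higher dimensions. Dickson \cite{Dick} treated sufficiently stretched connection functions and some models with infinite degrees. Mean-field exponents in hyperbolic space are studied in \cite{DH}.

Our proof of Theorem \ref{t:nonunique} uses none of these non-uniqueness theorems, but it borrows two ideas from \cite{OAI}. The first is to count the contacts of a cluster by comparing two explorations. The second is to consider bounded clusters with a distinguished endpoint whose law has small operator norm, and to improve them by gluing pieces of independent configurations. In \cite{OAI} such an amplification gives critical moment bounds, and it is followed by a triangle estimate and a deformation argument. We confine the displacements between the glued pieces to a suitable thin set. The gluing can then be undone in only few ways, and the operator bound follows directly, with or without unimodularity. We also adapt a comparison due to Vanneuville \cite{Van}.

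Section \ref{s:basic} collects standard tools. Sections \ref{s:general} and \ref{s:unique} deal with deletion stability and uniqueness. The converse is stated in Section \ref{s:hom}, prepared in Sections \ref{s:crit} and \ref{s:chain}, and proved in Section \ref{s:proof}. The results can be summarized as follows.

\medskip\noindent{\bf The general RCM:}
\begin{itemize}
\item Theorem \ref{t:general} bounds the mean number of mergers of clusters of size at least $n$ caused by an inserted point by $2/\sqrt n$.
\end{itemize}
\noindent{\bf The invariant RCM on a group $G$:}
\begin{itemize}
\item Theorem \ref{t:unique} gives uniqueness for amenable unimodular $G$, with arbitrary marks and without integrability.
\item Theorem \ref{t:nonunique} gives a non-uniqueness phase for all other $G$.
\item Corollary \ref{c:dich} states the resulting dichotomy.
\end{itemize}

\section{Basic properties of the RCM}\label{s:basic}

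In this section $\eta$ has a $\sigma$-finite diffuse intensity measure $\nu$, and $\varphi$ is arbitrary. We write $\BE_\nu$ if $\nu$ has to be displayed, and $\nu_W$ for the restriction of $\nu$ to $W$. Adding the points of a finite set $A$ to $\xi$, with independent edges, gives the graph $\xi^A$. We also write $\xi^x$, $\xi^{x,y}$ and so on. The cluster of $x$ in $\xi^x$ is $C^x$. A graph is identified with its vertex set when convenient, $\sim$ denotes adjacency, and $\sum_C$ is a sum over the clusters of $\xi$. For countable $A\subset\BX$ put
\[
\varphi(A,x):=1-\prod_{y\in A}(1-\varphi(x,y)),\qquad \varphi_\nu(A):=\int\varphi(A,x)\,\nu(dx).
\]

We use the multivariate Mecke equation in the form given in \cite[Section 3]{CL}. We also use the {\em FKG inequality}: two non-negative functions of $\xi^A$ which both increase, or both decrease, under the addition of points and edges are positively correlated. This follows from Harris' inequality given $\eta$ and from \cite[Theorem 20.4]{LP}. The points may carry independent marks.

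Let $\Lambda_\nu:=\sum_{j\ge0}\nu^j/j!$, regarded as a measure on finite subsets of $\BX$. Integrating several sets with respect to $\Lambda_\nu$ is the same as integrating their union with respect to $\Lambda_\nu$ and summing over its ordered partitions. If $\Xi[A]$ denotes the RCM on the finite vertex set $A$, then the Mecke equation gives, for measurable $F\ge0$,
\begin{equation}\label{e:cluster}
\BE[F(C^x);|C^x|<\infty]=\int\BE\big[F(\Xi[A\cup\{x\}]);\ \Xi[A\cup\{x\}]\text{ connected}\big]e^{-\varphi_\nu(A\cup\{x\})}\,\Lambda_\nu(dA).
\end{equation}
Suppose that $\varphi_\nu(\{y\})<\infty$ for all $y$. For $a>-1$ and measurable $W\ni x$ we then have
\begin{equation}\label{e:tilt}
\BE\big[(1+a)^{|C^x\cap W|-1}e^{-a\varphi_{\nu_W}(C^x)};\ |C^x|<\infty\big]\le1.
\end{equation}
Indeed, by \eqref{e:cluster} the left-hand side equals $\BP_{\nu+a\nu_W}(|C^x|<\infty)$; compare \cite[Theorem 8.3]{CL}.

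Given $h>0$, we sometimes colour each point of $\eta$ {\em green} with probability $1-e^{-h}$, independently. A cluster is green if it contains a green point. We need three versions of the spatial Markov property.
\begin{itemize}
\item[(M1)] Given $C^x$, the rest of $\xi$ is a RCM with intensity measure $(1-\varphi(C^x,\cdot))\nu$.
\item[(M2)] Given the union $U_0$ of the green clusters of $\xi$, the rest of $\xi$ is a RCM with intensity measure $e^{-h}(1-\varphi(U_0,\cdot))\nu$.
\item[(M3)] Given the ball of radius $j$ around $x$ in $\xi^x$, the remaining points form a Poisson process with intensity measure at most $\nu$. Their edges to each other and to the points at distance $j$ are independent, with probabilities given by $\varphi$.
\end{itemize}
For (M2), note that $U_0$ is unchanged if we alter an edge between two points outside $U_0$, or add a point which is neither green nor adjacent to $U_0$. Given $U_0$, the remaining points therefore satisfy the Mecke identity, which characterizes the Poisson process \cite[Theorem 4.1]{LP}. The same argument gives (M1), and (M3) is \cite[Theorem 7.1]{CL}.

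\section{Quantitative deletion stability}\label{s:general}

We remain in the setting of Section \ref{s:basic}. For $n\in\N\cup\{\infty\}$ let $N_n(x,W)$ be the number of clusters of $\xi$ which have at least $n$ points in $W$ and are adjacent to $x$ in $\xi^x$.

\begin{theorem}\label{t:general}
For every RCM, every measurable $W$ with $\nu(W)<\infty$ and every $n\in\N$,
\[
\int_W\BE\,(N_n(x,W)-1)^+\,\nu(dx)\le\frac{2\,\nu(W)}{\sqrt n}.
\]
\end{theorem}

\begin{proof}
Assume first that $\nu(\BX)<\infty$. Put $v:=2/\sqrt n$, $h:=v-1+e^{-v}$ and $g(k):=1-e^{-hk}$. For $x\in W$ let $k_1,k_2,\dots$ be the numbers of points in $W$ of the clusters adjacent to $x$. Let $k:=\sum_ik_i=|C^x\cap W|-1$ and $\Phi:=\varphi_{\nu_W}(C^x)$. By the Mecke equation,
\begin{equation}\label{e:count}
\int_W\BE\sum_ig(k_i)\,\nu(dx)=\BE\sum_Cg(|C\cap W|)\varphi_{\nu_W}(C)=\int_W\BE\Big[\Phi\,\frac{g(k+1)}{k+1}\Big]\nu(dx).
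\end{equation}
For $w\in(0,v)$ set $a:=1-e^{-w}$ and $u:=w-a$. The inequality $y\le e^{y-1}$ and \eqref{e:tilt}, with $-a$ in place of $a$, give
\[
a\,\BE\big[(\Phi-k)e^{-uk}\big]\le e^{-1}\,\BE\big[(1-a)^ke^{a\Phi}\big]\le e^{-1}.
\]
Here $u$ runs through $(0,h)$ and $du=a\,dw$. Since $g(k+1)/(k+1)\le\int_0^he^{-uk}du$, we obtain
\[
\BE\Big[\Phi\,\frac{g(k+1)}{k+1}-g(k)\Big]\le\int_0^h\BE\big[(\Phi-k)e^{-uk}\big]\,du\le\frac ve.
\]
The identity $g(i)+g(j)-g(i+j)=g(i)g(j)$ shows that
\[
\sum_ig(k_i)-g(k)\ge g(n)^2\,(N_n(x,W)-1)^+.
\]
Finally $h\ge v^2/(2+v)\ge1/n$, so that $e\,g(n)^2\ge e(1-e^{-1})^2>1$. Together with \eqref{e:count} this proves the assertion for finite $\nu$.

In general, take sets $B_j\uparrow\BX$ of finite measure containing $W$, and let $N_n^j$ be defined with the restriction of $\xi$ to $B_j$. Each cluster counted by $N_n(x,W)$ contains a finite connected subgraph which is adjacent to $x$ and has at least $n$ points in $W$. Hence $\liminf_jN^j_n(x,W)\ge N_n(x,W)$, and Fatou's lemma completes the proof.
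\end{proof}

\section{The stationary marked RCM on an amenable group}\label{s:unique}

From now on $G$ is a locally compact second countable group with identity $o$ and left Haar measure $\lambda_G$. In this section $\BX=G\times\BM$ and $\nu=t\lambda_G\otimes\BQ$, where $\BQ$ is a $\sigma$-finite measure on a Polish mark space $\BM$. If $\nu$ has atoms, we make it diffuse by an additional uniform mark which $\varphi$ ignores. Our only assumption on $\varphi$ is the invariance
\[
\varphi((zx,p),(zy,q))=\varphi((x,p),(y,q)),\qquad z\in G.
\]
The model in \cite{CL} is the case where $G=\R^d$, $\BQ(\BM)=1$ and the mean degree is finite.

\begin{theorem}\label{t:unique}
Let $G$ be amenable and unimodular, let $t>0$, and let $\BM_0\subset\BM$ be measurable with $\BQ(\BM_0)<\infty$. Then
\begin{equation}\label{e:amen}
\int_{\BM_0}\BE\,\big(N_n((o,p),G\times\BM_0)-1\big)^+\,\BQ(dp)\le\frac{2\,\BQ(\BM_0)}{\sqrt n},\qquad n\in\N.
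\end{equation}
If $\xi$ is irreducible, then almost surely at most one cluster has infinitely many points in $G\times\BM_0$.

In particular, if $\BQ$ is a probability measure, then the infinite clusters are deletion stable, and an irreducible $\xi$ has almost surely at most one infinite cluster.
\end{theorem}

The next lemma is the addition argument of \cite[Theorem 6.1]{CL}. We repeat it to show that finite degrees are not needed.

\begin{lemma}\label{l:add}
Let $\xi$ be any irreducible RCM and let $W\subset\BX$ be measurable. Suppose that $N_\infty(x,W)\le1$ a.s.\ for $\nu$-a.e.\ $x$. Then a.s.\ at most one cluster has infinitely many points in $W$.
\end{lemma}

\begin{proof}
Call such clusters large. The assumption and the Mecke equation show that, for each $j$ and $\nu^j$-a.e.\ $(x_1,\dots,x_j)$, the point $x_j$ is a.s.\ adjacent to at most one large cluster of $\xi^{x_1,\dots,x_{j-1}}$.

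If the assertion fails, then there is a set of pairs $(x,y)$ of positive measure for which $x$ and $y$ lie in different large clusters of $\xi^{x,y}$ with positive probability. For almost every pair, irreducibility provides some $j\ge1$ such that $\varphi(x,z_1)\varphi(z_1,z_2)\cdots\varphi(z_j,y)>0$ on a set of positive $\nu^j$-measure. (To ensure $j\ge1$, connect both $x$ and $y$ to a third point.) In $\xi^{x,y,z_1,\dots,z_j}$ this path is present with positive probability, independently of $\xi^{x,y}$. When $z_1,\dots,z_j$ are added in turn, one of them then joins two large clusters. This contradicts the first paragraph.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:unique}]
Let $K\ni o$ be compact and $\varepsilon>0$. Since $G$ is amenable, there is a compact set $B$ with $0<\lambda_G(K^{-1}B)\le(1+\varepsilon)\lambda_G(B)$; see \cite{EG}. By unimodularity, $F:=B^{-1}$ satisfies $\lambda_G(FK)\le(1+\varepsilon)\lambda_G(F)$. For $x\in F$ we have
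\[
N_n((x,p),FK\times\BM_0)\ge N_n((x,p),xK\times\BM_0)\overset{d}{=}N_n((o,p),K\times\BM_0).
\]
Apply Theorem \ref{t:general} with $W=FK\times\BM_0$ and divide by $t\lambda_G(F)$. Letting $\varepsilon\downarrow0$ and then $K\uparrow G$ gives \eqref{e:amen}.

If $\BM_1\supset\BM_0$ has finite measure, then $N_\infty(\cdot,G\times\BM_0)\le N_n(\cdot,G\times\BM_1)$. Use \eqref{e:amen} for $\BM_1$, let $n\to\infty$, and then let $\BM_1\uparrow\BM$. By invariance, $N_\infty(x,G\times\BM_0)\le1$ a.s.\ for $\nu$-a.e.\ $x\in\BX$. Now Lemma \ref{l:add} applies.
\end{proof}

\begin{example}
In the weight-dependent RCM of \cite{GHMM} the marks are uniform on $(0,1)$ and $\varphi((x,p),(y,q))=\varrho(g(p,q)|x-y|^d)$ for $x,y\in\R^d$. If $\varrho$ is positive near $0$ and $g$ is bounded, the model is irreducible and has at most one infinite cluster. The theorem in \cite{CL} needs $\varrho$ and $1/g$ to be integrable. This excludes, for instance, $g(p,q)=\max(p,q)^2$, although all degrees are then finite for integrable $\varrho$.
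\end{example}

\begin{example}
The hyperbolic space $\mathbb H^d$, $d\ge2$, is $\R^{d-1}\times(0,\infty)$ with $\BQ(dp)=p^{-d}dp$. The choice $\BM_0=[1,\infty)$ shows that an irreducible isometry invariant RCM has at most one cluster with infinitely many points in a given horoball. For related results on amenable subgroups of discrete groups see \cite{HP}.
\end{example}

\section{The homogeneous RCM}\label{s:hom}

In the rest of the paper there are no marks. Thus $\BX=G$ and $\nu=t\lambda$, where $\lambda:=\lambda_G$, and we write $dx$ for $\lambda(dx)$. We assume that $G$ is not discrete; a discrete group can be replaced by its product with a circle. The connection function has the form $\varphi(x,y)=\varphi(x^{-1}y)$, where $\varphi(x)=\varphi(x^{-1})$ and
\begin{equation}\label{e:int}
0<d_\varphi:=\int\varphi(x)\,dx<\infty.
\end{equation}
An invariant RCM on a homogeneous space $G/K$ with compact $K$ is covered by lifting $\varphi$ to $G$. Define
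\[
t_c:=\sup\{t:\BP_t(|C^o|=\infty)=0\},\qquad\tau_t(x):=\BE_t\,\varphi(C^o,x),\qquad\chi(t):=\int\tau_t(x)\,dx.
\]
Then $\tau_t(x)$ is the probability that $o$ and $x$ are connected in $\xi^{o,x}$.

For a measure $Q$ on $G$ let $\|Q\|\in[0,\infty]$ be the norm on $L^2(\lambda)$ of the operator
\[
T_Qf(x):=\int f(xy)\,Q(dy).
\]
A non-negative function is identified with the measure having this density. Its $L^2$-norm is written $\|\cdot\|_2$.

\begin{theorem}\label{t:nonunique}
Assume \eqref{e:int} and irreducibility, and let $G$ be non-amenable or non-unimodular. Then $0<t_c<\infty$, there is a.s.\ no infinite cluster at $t_c$, and $\|\tau_{t_1}\|<\infty$ for some $t_1>t_c$. For every $t\in(t_c,t_1]$ there are $\BP_t$-a.s.\ infinitely many infinite clusters, and they are not deletion stable.
\end{theorem}

Together with Theorem \ref{t:unique} and Lemma \ref{l:add} this gives the dichotomy.

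\begin{corollary}\label{c:dich}
For an irreducible homogeneous RCM satisfying \eqref{e:int} the following are equivalent.
\begin{itemize}
\item[{\rm(i)}] The group $G$ is amenable and unimodular.
\item[{\rm(ii)}] For every $t>0$ the infinite clusters are deletion stable.
\item[{\rm(iii)}] For every $t>0$ there is $\BP_t$-a.s.\ at most one infinite cluster.
\end{itemize}
\end{corollary}

We record some properties of $\|\cdot\|$. It is increasing and subadditive, and $\|Q*Q'\|\le\|Q\|\|Q'\|$. The adjoint of $T_Q$ is $f\mapsto f*Q$, and $\|\varphi\|_2^2\le d_\varphi$. Therefore
\begin{equation}\label{e:L2}
\int\varphi\,d(f*Q)\le\sqrt{d_\varphi}\,\|f\|_2\,\|Q\|,\qquad f\ge0.
\end{equation}
If $f\ge0$ is {\em symmetric}, that is $f(x)=f(x^{-1})$, then $T_f$ has the symmetric kernel $f(x^{-1}y)$, and Schur's test gives $\|f\|\le\int f\,d\lambda$. Let $\omega\colon G\to(0,\infty)$ be the reciprocal of the modular function. It is a continuous homomorphism with $\int f(xy)\,dx=\omega(y)\int f\,d\lambda$ and $\int f(x^{-1})\,dx=\int f\omega\,d\lambda$. Hence
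\begin{equation}\label{e:mod}
\|Q\|\le\int\omega^{1/2}\,dQ.
\end{equation}
Finally let $P:=\varphi/d_\varphi$, $T:=T_P$ and $\rho:=\|P\|>0$. The operator $T$ is symmetric and Markov.

\begin{lemma}\label{l:rho}
Under the assumptions of Theorem \ref{t:nonunique} we have $\rho<1$.
\end{lemma}

\begin{proof}
By irreducibility, $P$ is not concentrated on a proper closed subgroup. If $G$ is not unimodular, then $\omega$ is therefore not $P$-a.e.\ equal to its mean $\int\omega\,dP=1$. So \eqref{e:mod} and the strict Jensen inequality give $\rho<1$. Otherwise $G$ is unimodular and non-amenable. On a non-amenable group, a probability measure whose support generates a dense subgroup has spectral radius less than one in the regular representation \cite{DG}. As $T$ is self-adjoint, its spectral radius is $\rho$.
\end{proof}

In Sections \ref{s:crit} and \ref{s:chain} we assume only \eqref{e:int} and $\rho<1$.

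\section{A bound at the critical intensity}\label{s:crit}

In this section we show that the critical cluster size has a polynomially decaying tail.

\begin{proposition}\label{p:tail}
We have $1\le t_cd_\varphi\le(1-\rho)^{-1}$, and there are $c,\beta>0$ such that
\[
1-\BE_{t_c}e^{-h|C^o|}\le c\,h^\beta,\qquad h\in(0,1].
\]
\end{proposition}

We start with a Poisson version of the comparison in \cite{Van}.

\begin{lemma}\label{l:van}
Let $t,h>0$ and $q:=\BE_te^{-h|C^o|}$. Then
\[
\tau_{qt}(x)\le q^{-1}\,\BE_t\big[e^{-h|C^o|}\varphi(C^o,x)\big],\qquad x\in G.
\]
\end{lemma}

\begin{proof}
For finite $A\subset G$ let $V_j(A)$ be the set of vertices of $\xi^A$ within distance $j$ of $A$, and let $V(A):=\bigcup_jV_j(A)$. For $\nu\le t\lambda$ put $q_\nu(A):=\BE_\nu e^{-h|V(A)|}$. Since $V(A\cup\{y\})=V(A)\cup V(\{y\})$, the FKG inequality gives
\begin{equation}\label{e:q}
q_\nu(A\cup\{y\})\ge q\,q_\nu(A).
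\end{equation}
We claim that, for all such $A$ and $\nu$ and all bounded increasing $F\ge0$,
\begin{equation}\label{e:ind}
\BE_\nu\big[F(V_j(A))e^{-h|V(A)|}\big]\ge q_\nu(A)\,\BE_{q\nu}F(V_j(A)).
\end{equation}
This is trivial for $j=0$. Assume it for some $j$. The Poisson neighbours of $A$ form a Poisson process $B$ with finite intensity measure $\nu_1:=\varphi(A,\cdot)\nu$. The other points form an independent Poisson process with intensity measure $\nu_2:=\nu-\nu_1$. Hence $q_\nu(A)=e^{-h|A|}\BE q_{\nu_2}(B)$, and the left-hand side of \eqref{e:ind} for $j+1$ is at least
\[
e^{-h|A|}\,\BE\big[q_{\nu_2}(B)\tilde F(B)\big],\qquad\text{where }\tilde F(B):=\BE_{q\nu_2}F(A\cup V_j(B)).
\]
Weight the law of $B$ by $q_{\nu_2}(B)$ and normalize. The result has a density proportional to $q^{-|B|}q_{\nu_2}(B)$ with respect to the Poisson law with intensity measure $q\nu_1$. This density is increasing by \eqref{e:q}, and so is $\tilde F$. The FKG inequality now yields \eqref{e:ind} for $j+1$.

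It remains to take $A=\{o\}$, $\nu=t\lambda$ and $F=\varphi(\cdot,x)$, and to let $j\to\infty$.
\end{proof}

\begin{lemma}\label{l:tc}
We have $\chi(t)<\infty$ for $t<t_c$, and $1\le t_cd_\varphi\le(1-\rho)^{-1}$.
\end{lemma}

\begin{proof}
Counting paths gives $t_cd_\varphi\ge1$. Since $\varphi_\lambda(C^o)\le d_\varphi|C^o|$, Lemma \ref{l:van} gives $\chi(qt)\le d_\varphi/(qh)$. If $t<t_c$, then $q\to1$ as $h\to0$. Thus $\chi$ is finite on $(0,t_c)$.

Let $t<t_c$ and $f:=\varphi(C^o,\cdot)$. By the Mecke equation, $t\,\BE_t\int f(z)\varphi(z,y)(1-f(y))\,dz$ is the expected number of Poisson neighbours of $y$ in $\xi^{o,y}$ whose removal destroys an existing connection between $o$ and $y$. Such a neighbour is the penultimate vertex of every shortest path, so there is at most one. The expression is therefore bounded by $\tau_t(y)$. Integrating over $y$ and using $\langle f,Tf\rangle\le\rho\int f\,d\lambda$, we get $td_\varphi(1-\rho)\chi(t)\le\chi(t)$.
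\end{proof}

We now use the green points of Section \ref{s:basic}; the added point $o$ is never green. Let $U$ be the union of the green clusters of $\xi^o$ other than $C^o$. Define the random functions
\[
f:=\varphi(C^o,\cdot),\qquad g:=\BE_t[\varphi(U,\cdot)\mid C^o].
\]

\begin{lemma}\label{l:touch}
If $t<t_c$, then $\BE_t\langle f,g\rangle\le\sqrt{2h}\,\chi(t)$.
\end{lemma}

\begin{proof}
Put $k:=|C^o|-1$ and $\Phi:=t\int f(x)(1-\varphi(U,x))\,dx$. If $C^o$ is not green, then $U=U_0$ and $C^o$ is the cluster of $o$ in the RCM described in (M2). Applying \eqref{e:tilt} to that RCM gives, for $a>0$,
\[
1\ge\BE_t\big[(1+a)^ke^{-a\Phi};\ C^o\text{ not green}\big]=\BE_t\big[(1+a)^ke^{-a\Phi-hk}\big].
\]
The equality holds because $k$ and $\Phi$ do not depend on the colours in $C^o$. We have $\BE_tk=t\chi(t)$ and $\BE_t\Phi=t\chi(t)-t\,\BE_t\langle f,g\rangle$. Jensen's inequality and $\log(1+a)\ge a-a^2/2$ therefore yield $a\,\BE_t\langle f,g\rangle\le(h+a^2/2)\chi(t)$. Choose $a=\sqrt{2h}$.
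\end{proof}

As in \cite{HutLoc}, we combine this bound with the decay of a random walk.

\begin{proof}[Proof of Proposition \ref{p:tail}]
Let $t_c/2\le t<t_c$, so that $td_\varphi\ge1/2$. We first show that
\begin{equation}\label{e:harnack}
T\big((1-f)g\big)\le3g.
\end{equation}
Condition on $C^o$, and add a point $z$ to the remaining RCM, which has intensity measure $t(1-f)\lambda$ by (M1). Then $g(z)$ is the probability of the event $E$ that $z$ is adjacent to a green cluster. Call a neighbour of $z$ useful if it is green or adjacent to a green cluster of the graph formed by the non-neighbours of $z$. The event $E$ occurs exactly if there is a useful neighbour. Given the coloured graph of non-neighbours, the numbers of useful and of other neighbours are independent Poisson variables with total mean at most $td_\varphi$. A Poisson variable with mean $\mu$, conditioned to be positive, has mean at most $1+\mu$. So the expected degree of $z$ given $E$ is at most $1+td_\varphi$. On the other hand, by the Mecke equation, the expected number of neighbours of $z$ in green clusters is at least $td_\varphi T((1-f)g)(z)$. This proves \eqref{e:harnack}.

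By \eqref{e:harnack} we have $Tg\le3g+T(fg)$. Since $T^{j+1}f\le1$, it follows that
\[
\langle f,T^{j+1}g\rangle\le3\langle f,T^jg\rangle+\langle f,g\rangle,
\]
and hence $\langle f,T^jg\rangle\le4^j\langle f,g\rangle$.

Let $m(t)$ be the probability that an added point is adjacent to a green cluster of $\xi$. Such a cluster is contained in $C^o$ or in $U$. The FKG inequality thus gives, for distinct $x,y$,
\[
m(t)\tau_t(x)\le\BE_t f(x)f(y)+\BE_tf(x)g(y).
\]
Integrate against the kernel of $T^j$, $j\ge1$, and use Lemma \ref{l:touch}. After division by $\chi(t)$ we obtain
\[
m(t)\le\rho^j+4^j\sqrt{2h},
\]
which is also true for $j=0$. The event defining $m(t)$ is witnessed by a finite path, so $m$ is left-continuous and the bound holds at $t_c$ too. Now choose $j=\lfloor\log_4h^{-1/4}\rfloor$ and note that $\BE_{t_c}e^{-h|C^o|}=e^{-h}(1-m(t_c))$.
\end{proof}

\section{Chains of finite clusters}\label{s:chain}

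In this section the intensity is fixed. Rescaling $\lambda$, which does not change $\rho$, we take $t=1$. For $n\in\N$ consider the symmetric function
\[
\sigma_n(x):=\BE\sum_{C:|C|\le n}\varphi(C,o)\varphi(C,x),\qquad x\in G.
\]
We shall often use that $\BE\sum_C\varphi(C,o)\le d_\varphi$ and $\varphi_\lambda(C)\le d_\varphi|C|$. In particular $\sigma_n\le d_\varphi$ and $\int\sigma_n\,d\lambda\le d_\varphi^2n$.

\begin{proposition}\label{p:chain}
There is no $\alpha>0$ such that $\|\sigma_n\|\ge n^\alpha$ for all sufficiently large $n$.
\end{proposition}

The following notion is a variant of the local endpoint maps of \cite{OAI}. Let $H$ be a random connected graph with vertices in $G$ and $o\in H$, and let $Y$ be a random vertex of $H$. Write $I_H$ for the intensity measure of the vertex set and $Q_Y$ for the law of $Y$. We call $(H,Y)$ a {\em $(u,M,\delta)$-link} if
\[
|H|\le M,\qquad\|I_H\|\le M,\qquad\|Q_Y\|\le\delta,
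\]
and if, for all measurable $F\ge0$,
\begin{equation}\label{e:link}
u\,\BE F(H,Y)\le\BE\sum_{y\in C^o}F(C^o,y).
\end{equation}
A number $\gamma\in\R$ is {\em admissible} if there is a sequence of $(u,M,e^{-s})$-links along which
\[
s\to\infty,\qquad\log M=o(s),\qquad\log u\ge-\gamma s-o(s).
\]
The choice $F(H,y)=\I\{|H|\le M\}$ in \eqref{e:link} gives $u\le M$. Hence admissible numbers are non-negative.

\begin{lemma}\label{l:seed}
There is an admissible number.
\end{lemma}

\begin{proof}
Let $X_0=o,X_1,\dots,X_k$ be a random walk with step density $P$. Define a graph $H$ by joining consecutive points, and all other pairs independently according to $\varphi$. By \eqref{e:L2}, $\BE\varphi(X_j)\le\rho^{j-1}$. Hence the event $E$ that $H$ has at most $b:=2k/(1-\rho)$ edges has probability at least $1/2$. We have
\[
\BE F(H,X_k)=d_\varphi^{-k}\int_{\{|A|=k\}}\BE\sum_\pi F\big(\Xi[A\cup\{o\}],\text{end of }\pi\big)\,\Lambda_\lambda(dA),
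\]
where $\pi$ runs through the Hamiltonian paths of $\Xi[A\cup\{o\}]$ starting at $o$. A graph with at most $b$ edges has at most $2^b$ such paths. By \eqref{e:cluster}, the pair $(H,X_k)$ conditioned on $E$ is thus a link with
\[
u=2^{-b-1}d_\varphi^ke^{-(k+1)d_\varphi},\qquad M=2(k+1),\qquad\delta=2\rho^k.\qedhere
\]
\end{proof}

The next lemma provides a set which carries much of the mass of $\sigma_n$ and is almost missed by measures of small norm.

\begin{lemma}\label{l:thin}
If $\|\sigma_n\|\ge1$, then there is a Borel set $D\subset\{\omega\le1\}$ such that $\int_D\sigma_n\,d\lambda\ge\|\sigma_n\|/8$, and $Q(D)\le8d_\varphi^2n\|Q\|$ for every measure $Q$.
\end{lemma}

\begin{proof}
Choose $f\ge0$ with $\|f\|_2=1$ and $\langle f,T_{\sigma_n}f\rangle\ge\|\sigma_n\|/2$. Put $\psi(y):=\int f(x)f(xy)\,dx$. Then $\psi\le\omega^{1/2}$, and $\int\psi\,dQ=\langle f,T_Qf\rangle\le\|Q\|$ for every $Q$. By symmetry,
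\[
\int_{\{\omega\le1\}}\psi\sigma_n\,d\lambda=\iint\I\{\omega(y)\le\omega(x)\}f(x)f(y)\sigma_n(x^{-1}y)\,dx\,dy\ge\|\sigma_n\|/4.
\]
The set $\{\psi<(8d_\varphi^2n)^{-1}\}$ contributes at most $1/8$ to this integral. So we can take $D:=\{\omega\le1,\ \psi\ge(8d_\varphi^2n)^{-1}\}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:chain}]
Suppose that such an $\alpha$ exists. We show that if $\gamma$ is admissible, then so is $\gamma-\alpha/4$. By Lemma \ref{l:seed} this produces a negative admissible number, a contradiction.

Consider a $(u,M,\delta)$-link $(H,Y)$, with $\delta=e^{-s}$, from a sequence showing that $\gamma$ is admissible. Put
\[
n:=\lfloor e^{s/4}\rfloor,\qquad r:=\lfloor s\rfloor.
\]
Take $D$ from Lemma \ref{l:thin} and let $\zeta:=\int_D\sigma_n\,d\lambda\ge n^\alpha/8$. We take $s$ large, so that $M\le n$ and $\zeta\ge1$. Implicit constants below depend only on $d_\varphi$.

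\medskip\noindent{\em Step 1: the chain.}
A {\em connector} is a random pair $(S,Z)$, consisting of a graph and a point, with distribution
\[
\BE F(S,Z)=\zeta^{-1}\,\BE\sum_{C:|C|\le n}\int_DF(C,z)\,\varphi(C,o)\varphi(C,z)\,dz.
\]
It has the following properties.
\begin{itemize}
\item[(a)] The law $Q_Z$ has density $\I_D\sigma_n/\zeta\le d_\varphi/\zeta$, and $\|Q_Z\|\le1$ by \eqref{e:mod}.
\item[(b)] The intensity measure of $\{v^{-1}Z:v\in S\}$ has density at most $d_\varphi n$. To see this, substitute $z=vx$ and use $\varphi(C,z)\le1$.
\item[(c)] We have $\|I_S\|\le d_\varphi^2n^2$. Indeed, $T_{I_S}$ has a kernel bounded by $d_\varphi n\,J(x,v)$, where $J(x,v):=\BE[\varphi(C^v,x);|C^v|\le n]$. The integral of $J$ in either variable is at most $d_\varphi n$, so Schur's test applies.
\end{itemize}
Take $r$ copies $(\tilde H_i,Y_i)$ of the link and $r-1$ connectors $(\tilde S_i,Z_i)$, all independent. Place them one after the other by setting
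\[
a_1:=o,\quad b_i:=a_iY_i,\quad a_{i+1}:=b_iZ_i,\qquad H_i:=a_i\tilde H_i,\quad S_i:=b_i\tilde S_i.
\]
The {\em parts} $H_1,S_1,H_2,\dots,S_{r-1},H_r$ are a.s.\ disjoint. Join vertices of different parts independently according to $\varphi$, conditioned on $b_i\sim S_i$ and $a_{i+1}\sim S_i$ for all $i<r$. Let $E$ be the event that only consecutive parts are adjacent and that, for $2\le j\le r$, no part after $H_j$ meets $b_{j-1}D$.

\medskip\noindent{\em Step 2: $\BP(E)\ge1/2$.}
Let $I_j$ be the intensity measure of the points $b_j^{-1}v$, where $v$ ranges over the parts after $H_j$. Each part contributes $I_S$ or $I_H$, convolved with copies of $Q_Y$ and $Q_Z$. Hence $\|I_j\|\le r(d_\varphi^2n^2+M)=O(rn^2)$. By Lemma \ref{l:thin}, the expected number of these vertices $v$ in $b_{j-1}D$ is
\[
(Q_Z*Q_Y*I_j)(D)=O(rn^3\delta).
\]
By (a) and (b), the points $v^{-1}a_j$, $v\in H_{j-1}\cup S_{j-1}$, have an intensity function $f_j\le2d_\varphi n$ with integral at most $2n$. Thus $\|f_j\|_2=O(n)$. By \eqref{e:L2}, the expected number of edges from $H_{j-1}\cup S_{j-1}$ to the parts after $H_j$ is
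\[
\int\varphi\,d(f_j*Q_Y*I_j)=O(rn^3\delta).
\]
If only $v\in H_{j-1}$ is allowed, the intensity function has $L^2$-norm at most $M\sqrt{d_\varphi/\zeta}$. Convolving it with $I_H$ shows that the expected number of edges between $H_{j-1}$ and $H_j$ is at most $d_\varphi M^2\zeta^{-1/2}$. Altogether $\BP(E^c)=O(r^2n^3\delta+rM^2\zeta^{-1/2})$, and this tends to zero as $s\to\infty$.

\medskip\noindent{\em Step 3: trimming.}
Put $U_i:=H_i\cup H_{i+1}$, and call a point outside $U_i$ {\em free} if it is not adjacent to $U_i$. In $S_i$ choose, by a fixed measurable rule, a shortest path from the neighbours of $H_i$ to the neighbours of $H_{i+1}$. It may consist of one vertex. Its interior vertices are free. Let $C_i$ consist of this path and of all vertices of $S_i$ which are joined to its interior by a path of free vertices in $S_i$. Then $C_i$ is connected, exactly one of its vertices is adjacent to $H_i$, and exactly one is adjacent to $H_{i+1}$. Let $H^*$ be the graph induced on the union of all $H_i$ and $C_i$.

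On $E$ we have obtained a {\em decomposition} of $(H^*,b_r)$. By a decomposition of a finite graph with distinguished vertices $o$ and $y$ we mean a partition into non-empty connected sets $H_1,C_1,\dots,C_{r-1},H_r$, together with vertices $a_i,b_i\in H_i$, such that $a_1=o$, $b_r=y$ and the following hold.
\begin{itemize}
\item[(D1)] Two parts are adjacent exactly if they are consecutive. Each $H_i$ has at most $M$ vertices and at most two neighbours outside $H_i$.
\item[(D2)] For $2\le j\le r$ we have $a_j\in b_{j-1}D$, and no part after $H_j$ meets $b_{j-1}D$.
\end{itemize}
Let $\mathcal N(\cdot,y)$ be the number of decompositions. We claim that
\begin{equation}\label{e:glue}
\BE[F(H^*,b_r);E]\le u^{-r}\Big(\frac{e^{2d_\varphi}}{\zeta}\Big)^{r-1}\,\BE\Big[\sum_{y\in C^o}F(C^o,y)\,\mathcal N(C^o,y);\ |C^o|<\infty\Big].
\end{equation}
To prove this we use the following reference measure. The sets $H_1\setminus\{o\},C_1,\dots,H_r$ are integrated with respect to $\Lambda_\lambda$, edges are drawn independently according to $\varphi$, and the vertices $b_1,a_2,\dots,a_r,b_r$ are summed over their parts.

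By \eqref{e:link}, \eqref{e:cluster} and (a), the joint law of the triples $(H_i,a_i,b_i)$ has density at most
\[
u^{-r}\prod_{i\le r}e^{-\varphi_\lambda(H_i)}\prod_{i<r}\zeta^{-1}\sigma_n(b_i^{-1}a_{i+1}).
\]
Given these triples, the graphs $S_i$ with their edges to $U_i$ are independent. The law of the $i$-th one is $1/\sigma_n(b_i^{-1}a_{i+1})$ times the intensity measure of those clusters of $\xi$ which have at most $n$ points and are adjacent to $b_i$ and $a_{i+1}$ in $\xi^{U_i}$. Trimming maps distinct clusters to distinct sets $C$ of Poisson points. All but at most two points of such a set are free, and its free points have no free neighbour outside $C$. By the Mecke equation, the conditional law of $C_i$ with its edges to $U_i$ therefore has density at most
\[
\frac{e^{2d_\varphi}}{\sigma_n(b_i^{-1}a_{i+1})}\exp\Big(-\int\varphi(C_i,x)(1-\varphi(U_i,x))\,dx\Big).
\]
The factor $e^{2d_\varphi}$ accounts for the points which are not free. All other edges of $H^*$ are independent with probabilities given by $\varphi$. We multiply the densities and observe that
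\[
\varphi(H^*,x)\le\sum_{i\le r}\varphi(H_i,x)+\sum_{i<r}\varphi(C_i,x)(1-\varphi(U_i,x)).
\]
The total density is thus at most $u^{-r}(e^{2d_\varphi}/\zeta)^{r-1}e^{-\varphi_\lambda(H^*)}$. Now the partition property of $\Lambda_\lambda$ and \eqref{e:cluster} give \eqref{e:glue}.

\medskip\noindent{\em Step 4: $\mathcal N\le(3M^6)^r$.}
In any finite graph, a given vertex lies in at most $3M^3$ connected sets having at most $M$ vertices and at most two outside neighbours; compare \cite{FV}. Indeed, grow the set from this vertex, testing undecided neighbours in a fixed order. The set is determined by the sequence of answers, of which fewer than $M$ are positive and at most two are negative.

So there are at most $3M^4$ choices for $(H_1,b_1)$. Now fix $H_1,C_1,\dots,H_{j-1}$ and $b_{j-1}$. Suppose that two decompositions split the remaining vertices as $C_{j-1},H_j,R$ and as $C'_{j-1},H'_j,R'$, where $R$ and $R'$ are the unions of the later parts. We show that $H_j\cap H'_j\ne\emptyset$.

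Assume the contrary. By (D2), $a'_j$ lies in $b_{j-1}D$, hence not in $R$, hence in $C_{j-1}$. There is no edge between $C_{j-1}$ and $R$. The connected set $H_j'$ is therefore contained in $C_{j-1}$. By symmetry, $H_j\subset C'_{j-1}$. The connected set $H_j\cup R$ now avoids $H_j'$ and meets $C'_{j-1}$, so it is contained in $C'_{j-1}$. This is impossible, because it contains $y\in H'_j\cup R'$.

Thus every candidate for $H_j$ meets one fixed candidate, which leaves at most $M\cdot3M^3\cdot M^2$ choices for $(H_j,a_j,b_j)$. The set $H_j$ determines $C_{j-1}$: for $j<r$, the set $R$ is the component of $y$ after the removal of $H_j$, and for $j=r$ it is empty. The bound on $\mathcal N$ follows.

\medskip\noindent{\em Step 5: the new link.}
By Steps 2--4, the pair $(H^*,b_r)$ conditioned on $E$ is a link with parameters
\[
u^*=\frac12\Big(\frac{u}{3M^6}\Big)^r\big(\zeta e^{-2d_\varphi}\big)^{r-1},\qquad M^*=2r(d_\varphi^2n^2+n),\qquad\delta^*=2\delta^r.
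\]
Here $\|I_{H^*}\|$ is bounded in the same way as $\|I_j\|$, and the unconditioned law of $b_r$ is a convolution of $r$ factors $Q_Y$ and $r-1$ factors $Q_Z$. With $s^*:=rs-\log2$ we have $\delta^*=e^{-s^*}$, $\log M^*=o(s^*)$ and
\[
\log u^*\ge r\big(-\gamma s+\alpha s/4-o(s)\big)=-(\gamma-\alpha/4)s^*-o(s^*).
\]
Hence $\gamma-\alpha/4$ is admissible.
\end{proof}

\section{The non-uniqueness phase}\label{s:proof}

In this section we prove Theorem \ref{t:nonunique}. Let $\tau^\ell_t(x)$ be the probability that $o$ and $x$ have distance at most $\ell$ in $\xi^{o,x}$. This function is symmetric and integrable. A path of length at most $\ell$ survives a $q$-thinning of $\eta$ with probability at least $q^{\ell-1}$, so that
\begin{equation}\label{e:thinning}
\tau^\ell_{qt}\ge q^{\ell-1}\tau^\ell_t,\qquad0<q\le1.
\end{equation}

\begin{lemma}\label{l:crit}
If $t\|\tau_t^\ell\|<\ell$ for some $\ell\in\N$, then $\|\tau_t\|<\infty$.
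\end{lemma}

\begin{proof}
Let $1\le j\le\ell<L$. If the distance from $o$ to $x$ lies in $(\ell,L]$, then some Poisson point $z$ at distance $j$ from $o$ in $\xi^o$ is joined to $x$ by a path of length at most $L$ whose interior avoids the ball of radius $j$. By (M3) and the Mecke equation,
\[
\tau_t^L\le\tau_t^\ell+t\,(\tau_t^j-\tau_t^{j-1})*\tau_t^L,
\]
where $\tau_t^0:=0$. Averaging over $j$ gives $\|\tau_t^L\|\le\|\tau_t^\ell\|+(t/\ell)\|\tau_t^\ell\|\|\tau_t^L\|$. Hence $\|\tau_t^L\|$ is bounded in $L$, and monotone convergence applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:nonunique}]
By Lemma \ref{l:rho} and Proposition \ref{p:tail}, we have $0<t_c<\infty$ and there is no percolation at $t_c$. Rescale $\lambda$ so that $t_c=1$, and suppose that $\|\tau_t\|=\infty$ for all $t>1$. Lemma \ref{l:crit} and \eqref{e:thinning} give $t^\ell\|\tau_1^\ell\|\ge\ell$ for these $t$. Thus $\|\tau_1^\ell\|\ge\ell$ for all $\ell$.

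For large $n$ put $h:=n^{-1/2}$, $q:=\BE_1e^{-h|C^o|}$ and $\ell:=\lfloor h^{-\beta}/(2c)\rfloor$. Proposition \ref{p:tail} gives $q^\ell\ge1/2$. By \eqref{e:thinning} and Lemma \ref{l:van},
\[
\tau_1^\ell(x)\le2\,\BE_1\big[e^{-h|C^o|}\varphi(C^o,x)\big].
\]
The event $\{|C^o|\le n\}$ contributes at most $\varphi(x)+\sigma_n(x)$ to this expectation. The contribution of its complement has integral at most $d_\varphi ne^{-\sqrt n}\le d_\varphi$. So the symmetric function $(\tau_1^\ell-2\sigma_n)^+$ has integral, and hence norm, at most $4d_\varphi$. It follows that
\[
\|\sigma_n\|\ge\ell/2-2d_\varphi\ge n^{\beta/3}
\]
for all large $n$, contrary to Proposition \ref{p:chain}. Therefore $\|\tau_{t_1}\|<\infty$ for some $t_1>t_c$.

Let $t\in(t_c,t_1]$. All degrees are finite, so the existence of an infinite cluster is not affected by deleting the points in a compact set. This event is thus independent of the restriction of $\xi$ to every compact set. It has positive probability, and hence probability one.

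Suppose that the event $E$ of having exactly $j$ infinite clusters has positive probability for some $j\in\N$. For compact $B$ let $X_B$ be the number of points of $\eta$ in $B$ which lie in infinite clusters. By invariance, $\BE_t[X_B;E]=\kappa\lambda(B)$ for some $\kappa>0$. On $E$ there are at least $X_B^2/j$ connected ordered pairs of points in $B$. Consequently
\[
\kappa^2\lambda(B)^2/j\le t\lambda(B)+t^2\langle\I_B,T_{\tau_t}\I_B\rangle\le(t+t^2\|\tau_t\|)\lambda(B).
\]
Since $G$ is not compact, $\lambda(B)$ can be arbitrarily large, and we have a contradiction. So there are a.s.\ infinitely many infinite clusters. By Lemma \ref{l:add} they are not deletion stable.
\end{proof}

\begin{example}
If $G$ is connected, then \eqref{e:int} implies irreducibility, since $\varphi*\varphi$ is continuous and positive at $o$. Theorem \ref{t:nonunique} therefore applies to every connection function on $\mathbb H^d$, $d\ge2$, which depends only on the distance and has a finite positive integral. For all these models deletion stability fails just above $t_c$, and no stretching as in \cite{Dick} is needed. The same holds on every symmetric space of non-compact type, and on the affine group of the line, which is amenable but not unimodular.
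\end{example}

\begin{remark}
Integrability cannot be omitted from Theorem \ref{t:nonunique}, as $\varphi\equiv1$ shows. We have not determined which marked models on non-amenable groups have a non-uniqueness phase. We also do not know whether the exponent $1/2$ in Theorem \ref{t:general} is optimal.
\end{remark}

\begin{thebibliography}{99}\small
\bibitem{AKN} Aizenman, M., Kesten, H. and Newman, C.M. (1987). Uniqueness of the infinite cluster and continuity of connectivity functions for short and long range percolation. {\em Comm. Math. Phys.} {\bf 111}, 505--531.
\bibitem{BS} Benjamini, I. and Schramm, O. (1996). Percolation beyond $\mathbb Z^d$, many questions and a few answers. {\em Electron. Comm. Probab.} {\bf 1}, 71--82.
\bibitem{BK} Burton, R.M. and Keane, M. (1989). Density and uniqueness in percolation. {\em Comm. Math. Phys.} {\bf 121}, 501--505.
\bibitem{CL} Chebunin, M. and Last, G. (2024). On the uniqueness of the infinite cluster and the cluster density in the Poisson driven random connection model. arXiv:2403.17762.
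\bibitem{DG} Derriennic, Y. and Guivarc'h, Y. (1973). Th\'eor\`eme de renouvellement pour les groupes non moyennables. {\em C. R. Acad. Sci. Paris S\'er. A} {\bf 277}, 613--615.
\bibitem{Dick} Dickson, M. (2024). Non-uniqueness phase in hyperbolic marked random connection models using the spherical transform. arXiv:2412.12854.
\bibitem{DH} Dickson, M. and Heydenreich, M. (2025). Mean-field behaviour of the random connection model on hyperbolic space. arXiv:2505.09025.
\bibitem{EG} Emerson, W.R. and Greenleaf, F.P. (1967). Covering properties and F\o lner conditions for locally compact groups. {\em Math. Z.} {\bf 102}, 370--384.
\bibitem{FV} Fomin, F.V. and Villanger, Y. (2012). Treewidth computation and extremal combinatorics. {\em Combinatorica} {\bf 32}, 289--308.
\bibitem{GKN} Gandolfi, A., Keane, M. and Newman, C.M. (1992). Uniqueness of the infinite component in a random graph with applications to percolation and spin glasses. {\em Probab. Theory Related Fields} {\bf 92}, 511--527.
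\bibitem{GHMM} Gracar, P., Heydenreich, M., M\"onch, C. and M\"orters, P. (2022). Recurrence versus transience for weight-dependent random connection models. {\em Electron. J. Probab.} {\bf 27}.
\bibitem{HutHyp} Hutchcroft, T. (2019). Percolation on hyperbolic graphs. {\em Geom. Funct. Anal.} {\bf 29}, 766--810.
\bibitem{HutLoc} Hutchcroft, T. (2020). Locality of the critical probability for transitive graphs of exponential growth. {\em Ann. Probab.} {\bf 48}, 1352--1371.
\bibitem{HutNon} Hutchcroft, T. (2020). Nonuniqueness and mean-field criticality for percolation on nonunimodular transitive graphs. {\em J. Amer. Math. Soc.} {\bf 33}, 1101--1165.
\bibitem{HP} Hutchcroft, T. and Pan, M. (2024). Percolation at the uniqueness threshold via subgroup relativization. Preprint.
\bibitem{LP} Last, G. and Penrose, M. (2018). {\em Lectures on the Poisson Process.} Cambridge University Press.
\bibitem{MR} Meester, R. and Roy, R. (1996). {\em Continuum Percolation.} Cambridge University Press.
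\bibitem{OAI} OpenAI (2026). Nonuniqueness of percolation on nonamenable quasi-transitive graphs. Preprint, github.com/openai/math.
\bibitem{Pen} Penrose, M.D. (1991). On a continuum percolation model. {\em Adv. Appl. Probab.} {\bf 23}, 536--556.
\bibitem{Tyk} Tykesson, J. (2007). The number of unbounded components in the Poisson Boolean model of continuum percolation in hyperbolic space. {\em Electron. J. Probab.} {\bf 12}, 1379--1401.
\bibitem{Van} Vanneuville, H. (2025). Exponential decay of the volume for Bernoulli percolation via stochastic comparison. {\em Ann. H. Lebesgue} {\bf 8}.
\end{thebibliography}
\end{document}
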